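\documentclass[12pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Fr}{Fr}

\begin{document}

\title[Curves without points of small degree]{Curves over finite fields without points of small degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that over any finite field $\F_q$ there are curves of every large genus $g$ all of whose closed points have degree at least
$$2\log_q g-4\log_q\log_q g-c,$$
where $c$ is an absolute constant. By Weil's bound the coefficient $2$ is optimal. Earlier constructions of Clark and Elkies and of Stirpe give the coefficient $1$. As applications of the method, we find the asymptotic size of the smallest class number of a curve of genus $g$, and we prove that the exponent $2$ in Bach's bound for generators of the class group of a number field cannot be lowered. In an appendix we construct pointless curves of genus $O(q^{3/4})$ over every $\F_q$.
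\end{abstract}

\maketitle

\section{Introduction}

The \emph{minimal degree} $\delta(X)$ of a curve $X$ over $\F_q$ is the least degree of a closed point of $X$. Here and below, curves are smooth, projective and geometrically connected. Closed points play the part of closed geodesics, so $\delta(X)$ is an arithmetic counterpart of the systole. For a curve of genus $g\geq1$, Weil's bound gives
\begin{equation}\label{weilupper}
\delta(X)\leq 2\log_q(2g)+1.
\end{equation}
How large can $\delta(X)$ really be? Equivalently, what is the least genus $g(q,n)$ of a curve over $\F_q$ with no closed point of degree at most $n$? In 2005, E. Howe, K. Lauter and J. Top \cite{HLT} reported an unpublished construction of P. Clark and N. Elkies, which gives $g(q,n)=O(nq^n)$ for a fixed prime $q$. In 2013, C. Stirpe \cite{Sti} proved that $g(q,n)=O(q^n)$ for every fixed $q$. His curves satisfy
\begin{equation}\label{previous}
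\delta(X)\geq\log_q g-c_q,
\end{equation}
and this is the best earlier result known to us.

These bounds leave $g(q,n)$ anywhere between $q^{n/2}$ and $q^n$. The second value is the natural limit of interpolation arguments, because the projective line has about $q^n/n$ closed points of degree $n$ and each imposes a condition. A similar gap occurs for hyperbolic surfaces. There the systole is at most $2\log g+O(1)$, and P. Buser and P. Sarnak \cite{BS} reached $\frac43\log g$ by means of congruence coverings.

In this paper we close the gap for curves. For every $q$ and every $g\geq 6000q$ we construct a curve of genus $g$ over $\F_q$ with
\begin{equation}\label{result}
\delta(X)\geq 2\log_q g-4\log_q\log_q g-31.
\end{equation}
Thus $g(q,n)=q^{n/2+O(\log n)}$ for fixed $q$. The precise statement is Theorem \ref{main}.

Our starting point is the mechanism behind the systolic bounds of \cite{BS} and \cite{KSV}, in the form that P. Murillo gave it for spin groups \cite[Lemma 4.1]{Mur}. If an element of norm one is congruent to $1$ modulo $I$, then twice its real part is congruent to $2$ modulo $I^2$. Since the real part is bounded at the compact places, the element must have large height. The price is the degree of the covering, which is about $N(I)^{D}$ for a group of dimension $D$. We apply this to a \emph{binary} form, for which $D=1$. The coverings are then ring class fields of degree about $N(I)$, and a prime that splits completely in one of them either has norm at least $N(I)^2$ or is invariant under conjugation.

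This does not yet prove \eqref{result}, because the invariant primes produce many points of small degree. However, they split in \emph{every} covering of this kind. We therefore take a second covering of small degree and twist it by an extension of the constant field. This makes all the small invariant primes inert at once, and it increases the genus only by a factor polynomial in $n$.

The ingredients have appeared separately. A. Fiori \cite{Fio} used the absence of small split primes in Hilbert class fields to bound the least prime in Chebotarev's theorem from below. The comparison of a polynomial with its conjugate also underlies Berlekamp's negacyclic codes \cite{Ber}. Twisting by constants is a standard device from the proof of Chebotarev's theorem, and ray class fields are already the main tool of \cite{Sti}. To our knowledge the combination is new.

The method shows that two other consequences of the Riemann hypothesis are sharp. For fixed $q$, the smallest class number of a curve of genus $g$ is asymptotic to
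$$\Big(1-\frac1q\Big)\frac{e^{-\gamma}\,q^g}{2\log_q g},$$
where $\gamma$ is Euler's constant (Theorem \ref{classnumber}). There are also number fields, with arbitrarily large discriminant $\Delta$, whose class groups are not generated by the primes of norm at most $\frac18(\log|\Delta|/\log\log|\Delta|)^2$ (Theorem \ref{bach}). For $n=1$ and large $q$, our main theorem gives only $g(q,1)=O(q)$. We improve this to $O(q^{3/4})$ in Theorem \ref{pointless}, but we do not determine the true exponent in that case.

Section \ref{prelim} collects facts on curves and defines the congruence coverings. Section \ref{principal} studies the polynomials that split in them. In Section \ref{lower} we construct the twisted coverings and bound their minimal degree, and in Section \ref{genus} we bound their genus. The main theorem is proved in Section \ref{proof}. Sections \ref{classnumbers} and \ref{generators} contain the two applications, and the appendix treats pointless curves.

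\section{Preliminary material}\label{prelim}

\subsection{Points on curves}
Let $p$ be the characteristic of $\F_q$. For a curve $X$ of genus $g$ write $N_m(X)=|X(\F_{q^m})|$. Weil's theorem states that
\begin{equation}\label{weil}
|N_m(X)-q^m-1|\leq 2gq^{m/2}.
\end{equation}
We have $\delta(X)>n$ if and only if $N_m(X)=0$ for all $m\leq n$. In that case $2g\geq q^{n/2}$, which proves \eqref{weilupper}.

\subsection{Double coverings}
The minimal degree cannot decrease in a covering, so double coverings allow us to adjust the genus. Part (a) of the next lemma is a weak form of a result in \cite{EHK}.

\begin{lemma}\label{double}
Let $X$ be a curve of genus $g_0$ over $\F_q$.
\begin{enumerate}
\item[(a)] For every $g\geq10g_0+7$, the curve $X$ has a double covering of genus $g$.
\item[(b)] If $X$ has $b\geq1$ rational points, then it has a double covering of genus at most $10g_0+7+b$ without rational points.
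\end{enumerate}
\end{lemma}

\begin{proof}
Let $m\geq8(g_0+1)$, and let $B_m$ be the number of closed points of degree $m$. By \eqref{weil},
$$mB_m\geq N_m(X)-\sum_{d\leq m/2}N_d(X)\geq q^m-(6g_0+4)q^{m/2}\geq q^m/2.$$
Hence $B_m\geq2^{m/2}>2^{2g_0}$. A ramified separable double covering is geometrically connected. If its different has degree $2m$, then its genus is $2g_0-1+m$.

(a) Take $m=g-2g_0+1$. Suppose that $q$ is odd. The group $\Pic^0(X)/2\Pic^0(X)$ has at most $2^{2g_0}$ elements, so there are closed points $P\neq P'$ of degree $m$ with $P-P'=2D+\mathrm{div}(f)$. The covering $y^2=f$ is ramified exactly at $P$ and $P'$. If $q$ is even, use Riemann--Roch to choose $f$ whose polar divisor is a closed point of degree $m$, and take $y^2+y=f$. In both cases the different has degree $2m$.

(b) Take $m=8(g_0+1)+b$ and a closed point $P$ of degree $m$. By Riemann--Roch there is a function $f_0$ with polar divisor $P$ that vanishes at all the rational points. For odd $q$ take $y^2=c+f_0$, where $c\in\F_q$ is not a square. For even $q$ take $y^2+y=c+f_0$, where $c$ has absolute trace $1$. The covering is ramified at $P$, its different has degree at most $2m$, and every rational point is inert.
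\end{proof}

\subsection{The spin group of a binary form}\label{binary}
Put $B=\F_q[t]$ and $K=\F_q(t)$. The symbol $\deg$ always denotes the degree in $t$, and $|f|=q^{\deg f}$. Let $\sigma$ be the involution $t\mapsto1-t$, and put
$$x=t^2-t,\qquad A=\F_q[x].$$
Then $B=A\oplus At$. For $f=a+bt$ with $a,b\in A$ we have
$$f-\sigma(f)=(2t-1)b,\qquad f\sigma(f)=a^2+ab-xb^2.$$
In particular, $A$ is the ring of invariants of $\sigma$, in every characteristic. The ring $B$ is the even Clifford algebra of the form $a^2+ab-xb^2$ over $A$, and the elements of norm one in $K$ make up its spin group.

\begin{lemma}\label{splitiso}
If $d\in B$ is prime to $\sigma(d)$, then the natural map $A/d\sigma(d)A\to B/dB$ is an isomorphism.
\end{lemma}

\begin{proof}
An element of $A$ divisible by $d$ is also divisible by $\sigma(d)$, hence by $d\sigma(d)$, and the quotient lies in $A$. So the map is injective. Both rings have $|d|$ elements.
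\end{proof}

\subsection{Congruence coverings of the projective line}\label{coverings}
We use the following result of explicit class field theory; see \cite{Hay} or \cite[Chapter 12]{Ros}. For every nonconstant monic $I\in B$ there is an abelian extension of $K$ with group $(B/IB)^\times/\F_q^\times$. It is unramified outside $I$, the place $\infty$ splits completely in it, and the Frobenius element of a monic irreducible $\pi\nmid I$ is the class of $\pi$.

When $I\in A$, this group has the quotient
$$G_I=(B/IB)^\times\big/(A/IA)^\times,$$
which we write additively. We call the corresponding extension $L_I/K$ the \emph{congruence covering} of level $I$. The class in $G_I$ of a polynomial $f$ prime to $I$ is denoted by $[f]_I$. By construction,
\begin{equation}\label{invariantsplit}
[f]_I=0\quad\text{for every $f\in A$ prime to $I$.}
\end{equation}

\section{The degree of the polynomials in the principal class}\label{principal}

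Let $f=a+bt$ satisfy $[f]_I=0$, so that $I$ divides $b$. The element $s=f/\sigma(f)$ of the spin group is congruent to $1$ modulo $I$, and
$$s+\sigma(s)-2=\frac{(1+4x)\,b^2}{f\sigma(f)}.$$
This is the congruence modulo $I^2$ used in \cite[Lemma 4.1]{Mur}. The left side is bounded at $\infty$, so either it vanishes or its denominator is large. In our situation the conclusion can be read directly from $b$.

\begin{lemma}\label{key}
Let $I\in A$ be monic and nonconstant, and let $f\in B$ be prime to $I$ with $[f]_I=0$. Then $f\in A$ or $\deg f>\deg I$.
\end{lemma}

\begin{proof}
Write $f=a+bt$. Since $f$ is congruent modulo $IB$ to an element of $A$, the polynomial $I$ divides $b$. Suppose that $b\neq0$. Then $\deg(bt)$ is odd, while nonzero elements of $A$ have even degree. Hence $\deg f\geq\deg b+1>\deg I$.
\end{proof}

The lemma is useful because $G_I$ has only about $|I|^{1/2}$ elements. We shall need two levels.

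\begin{lemma}\label{levels}
\begin{enumerate}
\item[(a)] For every $r\geq1$ there is a monic $I\in A$ of degree $2r$ that is irreducible in $B$. The group $G_I$ has order $q^r+1$.
\item[(b)] For every even $e\geq4$ there is a monic irreducible $Q\in B$ of degree $e$ with $\sigma(Q)\neq Q$. For $J=Q\sigma(Q)\in A$, the group $G_J$ is cyclic of order $q^e-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The equation $\theta+\theta^{q^r}=1$ has $q^r$ solutions in $\F_{q^{2r}}$. Consider a solution of degree $d<2r$ over $\F_q$. If $d$ divides $r$, then $2\theta=1$. Otherwise $d=2d'$, where $r/d'$ is an odd integer at least $3$, and $\theta+\theta^{q^{d'}}=1$. So the number of such solutions is at most $\sum_{0\leq d'\leq r/3}q^{d'}<q^r$.

Let $I$ be the minimal polynomial of a solution of degree $2r$. Then $\sigma(I)$ is monic and irreducible, and it vanishes at the root $1-\theta=\theta^{q^r}$ of $I$. Hence $\sigma(I)=I$. The rings $B/IB$ and $A/IA$ are fields with $q^{2r}$ and $q^r$ elements, which gives the order of $G_I$.

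(b) If $\theta$ has degree $e$ and is conjugate to $1-\theta$, then $\theta^{q^{e/2}}=1-\theta$. This equation has at most $q^{e/2}$ solutions, and fewer than $2q^{e/2}$ elements of $\F_{q^e}$ have degree less than $e$. Since $3q^{e/2}<q^e$, some $\theta$ of degree $e$ is not conjugate to $1-\theta$. Let $Q$ be its minimal polynomial. We have $B/JB=B/QB\times B/\sigma(Q)B$. By Lemma \ref{splitiso}, the subring $A/JA$ projects isomorphically onto the first factor. Therefore $G_J\simeq(B/\sigma(Q)B)^\times$.
\end{proof}

\section{Lower bound for the minimal degree of $X_\tau$}\label{lower}

Fix $r\geq1$. Two applications of Bertrand's postulate give a prime $k\neq p$ with
$$4r+1<k<16r+4.$$
Let $I$ and $J$ be as in Lemma \ref{levels}, with $e=k-1$. They are coprime. Since $k$ divides $q^{k-1}-1$, there is a surjection $G_J\to\Z/k\Z$. We denote by $\chi(f)$ the image of $[f]_J$, and by $L'\subset L_J$ the corresponding extension of degree $k$.

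The field $L_I\cap L'$ is unramified over $K$ and split at $\infty$, so it equals $K$. Thus $L=L_IL'$ has Galois group
$$G=G_I\times\Z/k\Z.$$
Its constant field is $\F_q$, because $\infty$ splits completely in it. The extension $L\F_{q^k}/K$ therefore has group $G\times\Z/k\Z$ and constant field $\F_{q^k}$. For $\tau\in(\Z/k\Z)^\times$ consider the surjection
$$G_I\times\Z/k\Z\times\Z/k\Z\longrightarrow G,\qquad(u,v,w)\longmapsto(u,v-\tau w).$$
Its kernel maps onto the Galois group of $\F_{q^k}/\F_q$, so its fixed field has constant field $\F_q$. Let $X_\tau$ be the curve with this function field.

The covering $X_\tau\to\PP^1$ is abelian with group $G$ and is unramified outside $IJ$. For a monic irreducible $\pi\nmid IJ$,
\begin{equation}\label{frobenius}
\Frob_\pi=\big([\pi]_I,\ \chi(\pi)-\tau\deg\pi\big).
\end{equation}
The quotient $Y_\tau=X_\tau/G_I$ has degree $k$ over $\PP^1$ and is unramified outside $J$. In $Y_\tau$ the Frobenius element of $\infty$ is $-\tau$. That of $I$ is $-\tau\deg I$, since $\chi(I)=0$ by \eqref{invariantsplit}.

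For a power $f$ of a monic irreducible $\pi$ we write $\Lambda(f)=\deg\pi$.

\begin{proposition}\label{count}
For $1\leq m\leq4r$ we have
$$N_m(X_\tau)=|G|\sum_f\Lambda(f),$$
where $f$ runs over the monic prime powers of degree $m$ that are prime to $I$ and satisfy $[f]_I=0$ and $\chi(f)=\tau m$. None of these $f$ belongs to $A$.
\end{proposition}

\begin{proof}
Suppose that an abelian covering $Z\to\PP^1$ with group $H$ is unramified at a closed point $P$ of degree $d\mid m$. Each of the $d$ points of $\PP^1(\F_{q^m})$ supported on $P$ has $|H|$ preimages in $Z(\F_{q^m})$ if $\frac md\Frob_P=0$, and it has none otherwise.

The prime factors of $J$ have degree $k-1>m$, so they do not contribute. For $P=\infty$ or $P=I$, we have $\frac md\Frob_P=-\tau m\neq0$ in $Y_\tau$, because $0<m<k$. So these places do not contribute either. For any other $P=\pi$, put $f=\pi^{m/d}$. By \eqref{frobenius}, the condition $\frac md\Frob_\pi=0$ means that $[f]_I=0$ and $\chi(f)=\tau m$. This proves the formula. Finally, $\chi(f)=\tau m\neq0$, so $f\notin A$ by \eqref{invariantsplit}.
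\end{proof}

\begin{corollary}\label{mindegree}
For every $\tau\in(\Z/k\Z)^\times$ we have $\delta(X_\tau)>2r$.
\end{corollary}

\begin{proof}
By Lemma \ref{key}, a polynomial $f\notin A$ with $[f]_I=0$ has degree greater than $2r$. So the sum in Proposition \ref{count} is empty for $m\leq2r$.
\end{proof}

\section{The genus of $X_\tau$}\label{genus}

It remains to compare $r$ with the genus.

\begin{proposition}\label{genusbound}
The genus of $X_\tau$ is at most $514\,r^2q^r$.
\end{proposition}

\begin{proof}
The order $|G|=k(q^r+1)$ is prime to $p$, so the covering is tame. Its branch locus has degree at most $\deg(IJ)=2r+2(k-1)$. By the Riemann--Hurwitz formula, the genus is at most
$$1+k(q^r+1)(r+k-2).$$
Now $k\leq19r$, $r+k-2\leq18r$ and $q^r+1\leq\frac32q^r$.
\end{proof}

\section{Proof of the main theorem}\label{proof}

\begin{theorem}\label{main}
Let $q$ be a prime power and let $r\geq1$. For every integer $g\geq6000\,r^2q^r$ there is a curve of genus $g$ over $\F_q$ with no closed point of degree at most $2r$. In particular,
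$$\tfrac12\,q^{n/2}\leq g(q,n)\leq6000\,n^2q^{\lceil n/2\rceil}\qquad\text{for all }n\geq1,$$
and for every $g\geq6000q$ some curve of genus $g$ satisfies \eqref{result}.
\end{theorem}

\begin{proof}
By Proposition \ref{genusbound} and Lemma \ref{double}(a), the curve $X_\tau$ has a double covering $X$ of genus $g$. Corollary \ref{mindegree} gives $\delta(X)\geq\delta(X_\tau)>2r$. The upper bound for $g(q,n)$ follows by taking $r=\lceil n/2\rceil$, and the lower bound follows from \eqref{weil}.

Given $g\geq6000q$, choose the largest $r$ with $6000r^2q^r\leq g$. Then $6000(r+1)^2q^{r+1}>g$ and $r+1\leq2\log_q g$. Hence
$$\delta(X)\geq2r+1>2\log_q g-4\log_q(2\log_q g)-2\log_q6000-1,$$
which implies \eqref{result}.
\end{proof}

\textit{Remark}. For fixed $q$, the theorem determines $g(q,n)$ up to a factor $O(n^2)$, and we do not know whether this factor can be removed. For fixed even $n$, it determines $g(q,n)$ up to a constant as $q\to\infty$. For odd $n$ and large $q$, a gap of $\sqrt q$ remains.

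\section{Class numbers of curves}\label{classnumbers}

Let $h(X)=|\Pic^0(X)|$ be the class number of $X$. The \emph{Euler--Kronecker constant} $\gamma_X$ is the constant term at $s=1$ of the logarithmic derivative of the zeta function $\zeta_X(s)$.

Lower bounds for $h(X)$ in terms of $q$ and $g$ were given in \cite{LMD}. Asymptotically better ones come from truncating the Euler product, as Littlewood did for quadratic fields \cite{Lit}. For quadratic fields, the bound obtained in this way is expected to be off by a factor $2$; see \cite{GS}. The same kind of argument gives Ihara's bound $\gamma_X\leq2\log g+O_q(1)$ \cite{Iha}. We show that in the family of all curves the factor $2$ is really present in both bounds.

\begin{theorem}\label{classnumber}
Fix $q$, and let $X$ range over the curves of genus $g$ over $\F_q$. As $g\to\infty$,
$$\min_X h(X)\sim\Big(1-\frac1q\Big)\frac{e^{-\gamma}\,q^g}{2\log_q g}
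\qquad\text{and}\qquad\max_X\gamma_X\sim2\log g.$$
\end{theorem}

Corollary \ref{mindegree} controls the degrees up to $2r$, and Weil's bound controls those beyond $2r+O(\log r)$. For the degrees in between we use Selberg's sieve. In this section the implied constants may depend on $q$.

\begin{proposition}\label{sieve}
For $r\geq2$ and $2r<m\leq4r$,
$$\frac1{k-1}\sum_{\tau\in(\Z/k\Z)^\times}N_m(X_\tau)\ll\sqrt m\,q^m.$$
\end{proposition}

\begin{proof}
In Proposition \ref{count}, a given $f$ is counted for at most one $\tau$. So the average is at most $3mq^rR$, where $R$ is the number of monic prime powers $f=a+bt$ of degree $m$ with $I\mid b$.

Put $D=\lfloor m/2\rfloor$ and $z=\lfloor m/4\rfloor$. The coefficient $a$ lies in the space $V$ of polynomials in $x$ of degree at most $D$. There are at most $q^{\lfloor(m-1)/2\rfloor+1-r}$ choices for $b$, and hence at most $q^{m+1-r}$ pairs $(a,b)$.

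For monic $h\in B$ let $h^*$ be the monic associate of $\sigma(h)$. Let $\mathcal P$ contain exactly one member of each pair $\{\pi,\pi^*\}$ of distinct monic irreducibles. Let $\mathcal D$ be the set of squarefree products of members of $\mathcal P$ that have degree at most $z$.

Fix $b$ and choose $a$ uniformly in $V$. By Lemma \ref{splitiso}, the polynomial $a+bt$ is uniformly distributed modulo any squarefree product of members of $\mathcal P$ of degree at most $2z\leq D$. Put $u_\pi(a)=1-|\pi|$ if $\pi$ divides $a+bt$, and $u_\pi(a)=1$ otherwise. For $d\in\mathcal D$, the functions $u_d=\prod_{\pi\mid d}u_\pi$ are then orthogonal, with mean squares $\varphi(d)=\prod_{\pi\mid d}(|\pi|-1)$. Set
$$\Theta=\sum_{d\in\mathcal D}\frac{u_d}{\varphi(d)},\qquad S=\sum_{d\in\mathcal D}\frac1{\varphi(d)}.$$
The mean square of $\Theta$ is $S$, and $\Theta(a)=S$ whenever $a+bt$ has no prime factor of degree at most $z$. The proportion of such $a$ is therefore at most $1/S$.

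We now bound $S$ from below. Expanding $1/\varphi(d)$ in geometric series shows that $S\geq\sum|h|^{-1}$, where $h$ runs over the monic polynomials of degree at most $z$ with all prime factors in $\mathcal P$. Every monic polynomial can be written as $h_1h_2^*h_3$, where $h_1$ and $h_2$ have all their prime factors in $\mathcal P$ and $h_3^*=h_3$. Such an $h_3$ lies in $A$ or in $(2t-1)A$, so the sum of $|h_3|^{-1}$ over all possible $h_3$ is at most $3$. Consequently
$$\frac m4\leq z+1=\sum_{\substack{h\text{ monic}\\ \deg h\leq z}}\frac1{|h|}\leq3S^2.$$

A prime power of degree $m$ either has no prime factor of degree at most $z$, or is a power of one of the at most $2q^z$ primes of degree at most $z$. Hence
$$R\leq\sqrt{12/m}\;q^{m+1-r}+2q^{m/4}.$$
Since $r<m/2$, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{classnumber}]
Let $X$ have genus $g$, and put $\epsilon_m=N_m(X)q^{-m}-1$. Let $P(T)$ be the numerator of the zeta function. The functional equation gives $h(X)=P(1)=q^gP(1/q)$. Expanding $\log P(1/q)$ and $\zeta_X'/\zeta_X$ in terms of the $N_m(X)$, we obtain
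$$\log\frac{h(X)}{q^g}=\log\Big(1-\frac1q\Big)+\sum_{m\geq1}\frac{\epsilon_m}m,
\qquad\frac{\gamma_X}{\log q}=\frac12-\sum_{m\geq1}\epsilon_m.$$
Put $M=\lceil2\log_q g\rceil$. By \eqref{weil} we have $|\epsilon_m|\leq3q^{(M-m)/2}$, so $\sum_{m>M}|\epsilon_m|=O(1)$. Therefore
\begin{align}
\log\frac{h(X)}{q^g}&=\log\Big(1-\frac1q\Big)-\log M-\gamma+\sum_{m\leq M}\frac{N_m(X)}{mq^m}+O\Big(\frac1M\Big),\label{hformula}\\
\frac{\gamma_X}{\log q}&=M-\sum_{m\leq M}\frac{N_m(X)}{q^m}+O(1).\label{gformula}
\end{align}
The two sums are nonnegative. This gives the lower bound for $h(X)$ and the upper bound for $\gamma_X$.

For the opposite bounds, take the largest $r$ with $6000r^2q^r\leq g$. Then $0<M-2r\ll\log r$, and $M\leq4r$ when $g$ is large. By Corollary \ref{mindegree} and Proposition \ref{sieve}, some $\tau$ satisfies
$$\sum_{m\leq M}N_m(X_\tau)q^{-m}\ll\sqrt r\log r.$$
Let $X$ be a double covering of $X_\tau$ of genus $g$. Then $N_m(X)\leq2N_m(X_\tau)$, and $N_m(X)=0$ for $m\leq2r$. So the sum in \eqref{gformula} is $O(\sqrt r\log r)=o(M)$, and the sum in \eqref{hformula} is $O(r^{-1/2}\log r)=o(1)$.
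\end{proof}

\section{Generators of class groups}\label{generators}

Let $F$ be a number field with discriminant $\Delta_F$. Denote by $\beta(F)$ the least $y\geq1$ such that the prime ideals of norm at most $y$ generate the class group of $F$. Algorithms for class groups rely on the following result.

\begin{theorem}[Bach \cite{Bach}]
Under the generalized Riemann hypothesis, $\beta(F)\leq12(\log|\Delta_F|)^2$ for every number field $F\neq\Q$.
\end{theorem}

The constant has been improved \cite{GM}, and in computations $\beta(F)$ is usually far smaller than this bound \cite{BDF}. We know of no earlier lower bound that approaches the exponent $2$. The fields of Fiori \cite{Fio} have no small totally split primes, but they have many small primes of residue degree two, which might generate the class group.

A number field has no constant field by which to twist, so we cannot remove those primes as in Section \ref{lower}. Instead we confine them to a proper subgroup. For $N=3^j$ with $j\geq1$, let $H_N$ be the ring class field of the order $\Z+N\Z[i]$, and put $F_N=H_N(\sqrt{10})$.

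\begin{theorem}\label{bach}
We have $\beta(F_N)>N^2$. For all large $N$,
$$\beta(F_N)>\frac18\left(\frac{\log|\Delta_{F_N}|}{\log\log|\Delta_{F_N}|}\right)^2.$$
These statements are unconditional.
\end{theorem}

We recall the facts we need from \cite[\S7 and \S9]{Cox}. The extension $H_N/\Q(i)$ is abelian of degree $2N/3$, and its conductor divides $N$. An integral ideal of $\Z[i]$ prime to $3$ has trivial Artin symbol exactly when it has a generator in $\Z+N\Z[i]$. The next lemma is the analogue of Lemma \ref{key}, and is essentially Fiori's observation.

\begin{lemma}\label{squarenorm}
If a prime ideal of $F_N$ has norm at most $N^2$, then its norm is a perfect square.
\end{lemma}

\begin{proof}
It suffices to prove this for a prime $\mathfrak P$ of $H_N$. If $\mathfrak P$ divides $3$, its norm is a power of $9$. Otherwise let $\mathfrak p$ be the prime of $\Z[i]$ below it, and let $f$ be the residue degree of $\mathfrak P$ over $\mathfrak p$. Then $\mathfrak p^f=(a+Nbi)$ with $a,b\in\Z$ and $3\nmid a$. The norm of $\mathfrak P$ is $a^2+N^2b^2$, which exceeds $N^2$ unless $b=0$.
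\end{proof}

\begin{proof}[Proof of Theorem \ref{bach}]
Each quadratic subextension of $\Q(i,\sqrt2,\sqrt5)/\Q(i)$ is ramified above $2$ or $5$, whereas $H_N/\Q(i)$ is unramified outside $3$. So $F_N$ has degree $8N/3$ over $\Q$, and
$$F'=F_N(\sqrt2)=F_N(\sqrt5)$$
is a quadratic extension of $F_N$. For each prime number $\ell$, one of $\Q(\sqrt2)$ and $\Q(\sqrt5)$ is unramified at $\ell$. As $F_N$ is totally complex, $F'/F_N$ is unramified everywhere. Its Artin symbol is therefore a nontrivial character of the class group of $F_N$.

Let $\mathfrak q$ be a prime of $F_N$ above $\ell$ with norm at most $N^2$. By Lemma \ref{squarenorm}, its residue field contains $\F_{\ell^2}$. So the completion at $\mathfrak q$ contains the unramified quadratic extension of $\Q_\ell$, and hence it contains $\sqrt2$ or $\sqrt5$. Thus $\mathfrak q$ splits in $F'$, and its class lies in the kernel of the character. This proves that $\beta(F_N)>N^2$.

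The field $E=\Q(i,\sqrt{10})$ has discriminant $4\cdot40\cdot40=80^2$. The extension $F_N/E$ is abelian with conductor dividing $N$. By the conductor--discriminant formula, the root discriminant of $F_N$ lies between $\sqrt{80}$ and $\sqrt{80}\,N$. Hence
$$N\leq\log|\Delta_{F_N}|\leq\tfrac83N\log(9N).$$
It follows that
$$N\geq\frac38\cdot\frac{\log|\Delta_{F_N}|}{\log\log|\Delta_{F_N}|+\log9}.$$
Since $(3/8)^2>1/8$, the proof is complete.
\end{proof}

\appendix
\section{Pointless curves}

A curve over $\F_q$ is \emph{pointless} if it has no rational point. Weil's bound shows that $g(q,1)\geq\sqrt q/2$. The upper bounds valid for all $q$ in \cite{BG} and \cite{Pog} are linear in $q$. Much smaller genus occurs for special prime powers \cite{Yek}, but over prime fields we know of no earlier bound with an exponent below $1$.

\begin{theorem}\label{pointless}
There is an absolute constant $C$ such that every finite field $\F_q$ admits a pointless curve of genus at most $Cq^{3/4}$.
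\end{theorem}

We apply the congruence modulo $I^2$ once more, now to endomorphisms of elliptic curves, with Hasse's inequality as the bound at the compact place. For the Frobenius endomorphism this congruence is classical \cite{Sch}. Points on twists of modular curves by Atkin--Lehner involutions were studied in \cite{Ozm}.

\begin{proof}
Choose distinct primes $\ell,\ell'\in\{3,5,7\}$ different from $p$. There is a positive integer $u\leq70$, prime to $p$, with $uq\equiv1\pmod{\ell\ell'}$. Let $M$ be the least power of $\ell$ with $M^2>4\sqrt{uq}$, and put $N=\ell'M$. Then $N=O(q^{1/4})$.

We first claim that there is an integer $\lambda$ with $\lambda^2\equiv uq\pmod N$ such that
\begin{equation}\label{notrace}
\lambda^2-a\lambda+uq\not\equiv0\pmod{N^2}\quad\text{for all integers $a$ with }|a|\leq2\sqrt{uq}.
\end{equation}
By Hensel's lemma, $uq$ has a square root $\lambda_0$ modulo $M^2$. Choose integers $\lambda_\pm$ with $\lambda_\pm\equiv\lambda_0\pmod{M^2}$ and $\lambda_\pm\equiv\pm1\pmod{\ell'}$. Suppose that \eqref{notrace} fails for both, say for the integers $a_\pm$. Then $a_\pm\equiv2\lambda_0\pmod{M^2}$ and $|a_+-a_-|<M^2$, so $a_+=a_-$. But $a_\pm\equiv\pm2\pmod{\ell'}$, and $\ell'$ is odd. This contradiction proves the claim.

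Let $Y$ be the fine moduli scheme over $\F_q$ of quadruples $(E,H,P_1,P_2)$. Here $E$ is an elliptic curve, $H$ is a cyclic subgroup of order $u$, and $(P_1,P_2)$ is a basis of $E[N]$. Since $N\geq3$, $\gcd(u,N)=1$ and $p\nmid uN$, the following facts hold \cite{DR}, \cite[Chapter 10]{KM}. The scheme $Y$ is smooth and affine of dimension one. Its geometric components are indexed by the value $\zeta$ of the Weil pairing of $P_1$ and $P_2$. Each component has the same genus and number of cusps as the complex modular curve of $\Gamma_0(u)\cap\Gamma(N)$, and both are $O(N^3)$.

With $\psi\colon E\to E/H$ the quotient isogeny, define
$$w(E,H,P_1,P_2)=\big(E/H,\ E[u]/H,\ \lambda^{-1}\psi(P_1),\ \lambda^{-1}\psi(P_2)\big).$$
This map is defined over $\F_q$. Its square multiplies $P_1$ and $P_2$ by $u\lambda^{-2}$, so $w$ is an automorphism of $Y$ of finite order. Let $Y'$ be the twist of $Y$ by $w$. It has the same geometric points as $Y$, and Frobenius acts on them by $w\circ\Fr$, where $\Fr$ is the $q$-power Frobenius of $Y$. This action sends $\zeta$ to $\zeta^{uq\lambda^{-2}}=\zeta$. So every geometric component of $Y'$ is defined over $\F_q$. Let $Z$ be the smooth compactification of one of them.

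Suppose that $(E,H,P_1,P_2)$ is fixed by $w\circ\Fr$. Compose the Frobenius isogeny $E\to E^{(q)}$, the quotient map by $H^{(q)}$, and the resulting isomorphism with $E$. We obtain an endomorphism $\mu$ of $E$ of degree $uq$ that acts as $\lambda$ on $E[N]$. Since multiplication by $N$ is separable, $\mu-\lambda=N\nu$ for some endomorphism $\nu$. If $a$ is the trace of $\mu$, then
$$\lambda^2-a\lambda+uq=\deg(\mu-\lambda)=N^2\deg\nu.$$
The degree form is nonnegative on $\Z+\Z\mu$, so $|a|\leq2\sqrt{uq}$. This contradicts \eqref{notrace}.

Thus all the rational points of $Z$ are cusps, and there are $O(N^3)$ of them. By Lemma \ref{double}(b), either $Z$ or one of its double coverings is pointless and has genus $O(N^3)=O(q^{3/4})$.
\end{proof}

\end{document}
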